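# The $2j-k$ and $j-2k$ Determinants on the Unit Circle: Large-Size Asymptotics and Weyl Laws for Slant Toeplitz Operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Szegő's first limit theorem describes both the determinant and the eigenvalues of a large Toeplitz matrix. We prove analogues of both statements for slanted moment matrices. We evaluate the $pj-k$ determinants at fixed offset, up to a factor $\exp O(n^{2-\eta})$, for exponentials of Laurent polynomials and for symbols with a Fisher–Hartwig singularity. We then prove Weyl laws, with explicit constants and power-saving remainders, for the eigenvalues of slant Toeplitz operators. These eigenvalues are Ruelle resonances. The results cover the doubling map with every non-trivial real trigonometric potential, at all inverse temperatures outside a set of Hausdorff dimension zero, and Arnold's cat map with a random analytic weight. We also show that Ruelle's exponential bound is sharp in prescribed families of nonlinear expanding maps.

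## 1. Introduction

Gharakhloo and Witte introduced the $2j-k$ and $j-2k$ bi-orthogonal systems in [GW1], where they raised the problem of the large-size behavior of the slanted determinants. In [GW2] they prepared for an asymptotic analysis by characterizing the polynomials through $3\times3$ Riemann–Hilbert problems. The present paper addresses the asymptotic problem.

Fix an integer $p\ge2$. Write $w_m$ for the Fourier coefficients of a symbol $w$ on the unit circle $\mathbb T$, and put $\Delta(z)=\prod_{i<j}(z_j-z_i)$. The determinants in question are

$$
D_n^{(r)}[w]:=\det_{0\le j,k<n}(w_{pj-k+r})=\frac1{n!}\int_{\mathbb T^n}\Delta(z)\Delta(z^{-p})\prod_i w(z_i)z_i^{-r}\frac{dz_i}{2\pi i z_i}. \tag{1}
$$

The $j-pk$ determinant with offset $s$ equals $D_n^{(-s)}[w(1/z)]$, so it needs no separate treatment. The interaction in (1) is complex and the integral is tiny because of cancellation. This is why the positivity arguments of the Toeplitz theory do not apply.

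The case $p=2$, $w=e^{z+u/z^2}$ governs moments of derivatives of characteristic polynomials over the symplectic and orthogonal groups [ABPRW, AGKW]. Exponentials of polynomials of higher degree give the Vorob'ev–Yablonski polynomials and their generalizations [BB, BBB]. Earlier asymptotic results on Toeplitz minors allow only boundedly many displaced rows and columns [BD, TW, K]. For the Hankel counterpart of (1) with a positive weight, see [C].

The matrices in (1) are sections of the *slant Toeplitz operator* [H]

$$
\mathcal L_w=(w_{pj-k})_{j,k\in\mathbb Z},\qquad \mathcal L_wf(z)=\frac1p\sum_{\zeta^p=z}w(\zeta)f(\zeta).
$$

This is also the transfer operator of $z\mapsto z^p$ with weight $w$. For analytic $w$ it is of trace class on the Hardy space of a thin annulus. Its non-zero eigenvalues $\lambda_1,\lambda_2,\dots$, listed by decreasing modulus with algebraic multiplicity, are the *Ruelle resonances*. They are the non-zero limits of the eigenvalues of $(w_{pj-k})_{|j|,|k|\le n}$. We have

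$$
\prod_i(1+\lambda_ix)=\sum_{n\ge0}c_nx^n,\qquad c_n=\sum_{S\subset\mathbb Z,\ |S|=n}\ \det_{j,k\in S}(w_{pj-k}), \tag{2}
$$

and we set

$$
N(R):=\#\{i:|\lambda_i|\ge e^{-R}\}.
$$

Upper bounds for $N(R)$ go back to Ruelle [Ru]. For analytic Anosov maps in dimension $g$, Jézéquel [J] proved $N(R)=O(R^g)$. Asymptotic formulas are known in special cases, such as maps built from Blaschke products [BJS, SBJ] and the Gauss map [A]. For dense sets of systems there are lower bounds along subsequences [N, BN, J]. We know of no earlier Weyl law in the settings considered below.

### 1.1. Main Results

The first group of results concerns the determinants. For $d\ge1$ and $t\ne0$ put

$$
a_{d,t}(x):=\frac{p-1}{2d}\,x^2\Big(\log\frac{px}{d|t|}-\frac32\Big),\qquad a_{d,t}(0):=0 .
$$

Throughout, $\eta>0$ depends only on $p$ and on the degrees of the polynomials involved, and it may decrease from line to line. "For nearly every $\beta$" means for all $\beta\in\mathbb C$ outside a set of Hausdorff dimension zero. This includes almost every real $\beta$. Implied constants may depend on the symbol and the offset.

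**Theorem 1.** *Let $r\in\mathbb Z$ and $V(z)=tz^d+\sum_{k=-d'}^{d-1}t_kz^k$, where $t\neq0$, $d,d'\ge1$ and $\gcd(d,p)=1$. Consider the formula*

$$
\log|D_n^{(r)}[e^V]|=-a_{d,t}(n)+O(n^{2-\eta}). \tag{3}
$$

1. *The upper bound in (3) holds for every $V$.*
2. *Formula (3) holds for every $t\ne 0$ and almost every $(t_k)\in\mathbb C^{d+d'}$.*
3. *Let $r\ge0$. For every $V$ and nearly every $\beta$, formula (3) holds for the potential $\beta V$ as $n\to\infty$ through multiples of $d$.*

Some restrictions are unavoidable. For $p=2$ and $r=0$, the determinant of $e^{z^3}$ vanishes when $n\equiv2\pmod 3$, and that of $e^{z^2}$ vanishes for all $n\ge2$.

**Theorem 2.** *Let $\gamma_\pm\notin\mathbb Z$ satisfy $\operatorname{Re}(\gamma_++\gamma_-)>-1$. For every Laurent polynomial $V$, every $r\in\mathbb Z$ and nearly every $\beta$,*

$$
\log\big|D_n^{(r)}\big[(1-z)^{\gamma_+}(1-z^{-1})^{\gamma_-}e^{\beta V}\big]\big|=-\kappa_pn^2+O(n^{2-\eta}),
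$$

*where $\kappa_p=\frac{p-1}2\log p-\frac{(p-1)^2}{2p}\log(p-1)$.*

To describe typical symbols of a given regularity, let $\phi\ge0$ be an even function on $\mathbb Z^g$. A *random symbol of type $\phi$* has coefficients

$$
w_m=u_m+e^{-\phi(m)}\xi_m,\qquad m\in\mathbb Z^g .
$$

Here $u_m=O(e^{-\phi(m)})$ is deterministic and the $\xi_m$ are the Fourier coefficients of real white noise. Thus they are Gaussian with $\mathbb E|\xi_m|^2=1$, and independent apart from the relation $\xi_{-m}=\overline{\xi_m}$.

**Theorem 3.** *Let $p>q\ge1$ be integers and $r\in\mathbb Z$. Let $w$ be a random symbol on $\mathbb T$ of type $\kappa|m|^\alpha$, where $\kappa,\alpha>0$. Almost surely,*

$$
\lim_{n\to\infty}\frac{\log|\det_{0\le j,k<n}(w_{pj-qk+r})|}{n^{1+\alpha}}=-\frac{\kappa}{1+\alpha}\times\begin{cases}(p-q)^\alpha,&\alpha\ge1,\\ (p-q)p^{\alpha-1},&\alpha\le1.\end{cases}
$$

The second and main group of results concerns the eigenvalues. For $R>0$ let $\nu_{d,t}(R)$ be the positive solution of $a_{d,t}'(\nu)=R$, that is,

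$$
\frac{p-1}{d}\,\nu\log\frac{p\nu}{e\,d|t|}=R .
$$

**Theorem 4.** *Let $V$ be a Laurent polynomial with extreme terms $\tau_+z^{d_+}$ and $\tau_-z^{-d_-}$, where $d_\pm\ge1$ are coprime to $p$. Consider the Weyl law for $\mathcal L_{e^V}$,*

$$
N(R)=\nu_{d_+,\tau_+}(R)+\nu_{d_-,\tau_-}(R)+O(R^{1-\eta}). \tag{4}
$$

1. *If $|\tau_+|=|\tau_-|$, then (4) holds for the potential $\beta V$ for nearly every $\beta$.*
2. *If $V=\tau_+z+\tau_-/z$, then (4) holds for all $\tau_\pm>0$.*

*In particular, if $V$ is real on $\mathbb T$ with top term $tz^d$, then for nearly every $\beta$ the eigenvalues of $\mathcal L_{e^{\beta V}}$ satisfy*

$$
\log|\lambda_n|=-\frac{p-1}{2d}\,n\log\frac{pn}{2e\,d|\beta t|}+O(n^{1-\eta}). \tag{5}
$$

**Remark 1.** For prime $p$ the coprimality condition is only a normalization. Conjugating by multiplication by $e^{cz^k}$ adds $c(z^{pk}-z^k)$ to $V$ without changing the spectrum. In this way all non-zero frequencies divisible by $p$ can be removed. So (5) applies, after this reduction, to *every* real trigonometric polynomial that is not cohomologous to a constant. For $p=2$ the same conjugation turns $e^{z+u/z^2}$ into $e^{z+u/z}$, so (4) gives the spectrum for the weight of [ABPRW] for every $u>0$.

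For random symbols we can work in any dimension. Let $A$ be a diagonalizable $g\times g$ integer matrix whose eigenvalues $\Lambda_i$ are positive and different from $1$. Choose any real linear coordinates with $(Am)^{(i)}=\Lambda_im^{(i)}$. The operator $\mathcal L_w=(w_{Aj-k})_{j,k\in\mathbb Z^g}$ is the weighted transfer operator of $x\mapsto A^{\mathsf T}x$ on the torus. It is of trace class on a space described in Section 5, and (2) holds with $S\subset\mathbb Z^g$.

**Theorem 5.** *Let $w$ be a random symbol of type $\phi(m)=\sum_i|m^{(i)}|$. Almost surely,*

$$
N(R)=\frac{\operatorname{vol}\{x\in\mathbb R^g:\phi(x)\le1\}}{|\det(A-I)|}\,R^g+O\big(R^{g-1/2}\sqrt{\log R}\big).
$$

For $z\mapsto z^p$ and $\phi=\kappa|m|$ this gives $N(R)\sim 2R/((p-1)\kappa)$. For the cat map $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with orthonormal eigencoordinates multiplied by $\kappa$, it gives $N(R)\sim2R^2/\kappa^2$.

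The last result concerns nonlinear maps with no extra weight.

**Theorem 6.** *Let $v$ be a real trigonometric polynomial of degree $d\ge1$ coprime to $p$. Let $I$ be the interval of real $\beta$ for which $T_\beta(x)=px+\beta v(x)$ satisfies $T_\beta'>1$. For all $\beta\in I$ outside a set of logarithmic capacity zero, $T_\beta$ has infinitely many Ruelle resonances on $\mathbb R/2\pi\mathbb Z$, and*

$$
0<\limsup_{n\to\infty}|\lambda_n|^{1/n}<1 .
$$

The upper bound is Ruelle's. Bandtlow and Naud [BN] obtained lower bounds for a dense set of maps by deforming to Blaschke products. Theorem 6 applies inside a prescribed family, such as $2x+\beta\sin x$.

**Remark 2.** Several ideas used below come from elsewhere. Subharmonicity in a parameter was used to obtain generic lower bounds for resonances in [CH, DV, N, BN]. Almost sure Weyl laws for randomly perturbed non-normal operators appear in [HS]. Isolating a monomial of a Toeplitz minor that cannot cancel is the idea of acyclic matchings [AFKL]. The main new estimate is Proposition 1, a bound for complex integrals like (1) which is sharp through order $n^2$.

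**Remark 3.** We do not obtain constant terms, or asymptotics of the bi-orthogonal polynomials. We also do not know whether any $\beta\ne0$ is really exceptional in Theorems 4 and 6.

### 1.2. Outline

Section 2 proves the bound for the multiple integral. Section 3 combines it with the evaluation of a single Taylor coefficient to prove Theorems 1 and 2. Section 4 applies the same scheme to the coefficients $c_n$ and proves Theorem 4. Random symbols are treated in Section 5, and nonlinear maps in Section 6.

## 2. A Sharp Bound for the Slanted Multiple Integral

We use two model weights,

$$
\text{(E)}\quad w^0=e^{tz^d},\ \ \gcd(d,p)=1;\qquad\qquad \text{(F)}\quad w^0=(1-z)^{\gamma_+}(1-z^{-1})^{\gamma_-}.
$$

For $x\in\mathbb Z^\ell$ put $M(x)=\det_{0\le j,k<\ell}(w^0_{x_j-k})$. In case (E), all estimates are uniform for $t$ in compact subsets of $\mathbb C\setminus\{0\}$.

### 2.1. Minors of the Model Weights

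For distinct non-negative integers $x_j$ and $0\le c<d$, let $X_c$ be the set of those $x_j$ congruent to $c$ modulo $d$. Put $Y_c=(X_c-c)/d$ and

$$
H(x)=\prod_{c=0}^{d-1}\frac{|\Delta(Y_c)|}{\prod_{y\in Y_c}y!}.
$$

The following evaluations are classical; see [JK, GT].

**Lemma 1.** *In case (E), $M(x)=0$ unless the $x_j$ are distinct and non-negative and $|X_c|=\#\{0\le k<\ell:k\equiv c \bmod d\}$ for every $c$. If these conditions hold, then*

$$
|M(x)|=|t|^{(\sum x_j-\binom\ell2)/d}H(x). \tag{6}
$$

*In case (F),*

$$
|M(x)|=|\Delta(x)|\prod_{j=0}^{\ell-1}\left|\frac{\Gamma(1+\gamma_++\gamma_-+j)}{\Gamma(\ell+\gamma_+-x_j)\,\Gamma(1+\gamma_-+x_j)}\right|. \tag{7}
$$

*Proof.* In case (E) the matrix splits by residues modulo $d$ into blocks with entries $t^{y-l}/(y-l)!$. Since $y!/(y-l)!$ is a monic polynomial in $y$ of degree $l$, each square block reduces to a Vandermonde determinant.

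In case (F) we have $w_m^0=(-1)^m\Gamma(1+\gamma_++\gamma_-)/[\Gamma(1+\gamma_+-m)\Gamma(1+\gamma_-+m)]$. After removing signs and row factors, the entries become $\pi_k(x_j)$, where

$$
\pi_k(x)=\prod_{i=k+1}^{\ell-1}(\gamma_++i-x)\prod_{i=0}^{k-1}(\gamma_-+x-i).
$$

These polynomials have degree $\ell-1$, so their determinant is a constant times $\Delta(x)$. The constant is found at $x_j=j-\gamma_-$, where the matrix is triangular. $\square$

Stirling's formula gives, for fixed $\theta>0$,

$$
\sum_{j<\ell}\log\Gamma(1+\theta j)=\frac{\theta\ell^2}2\Big(\log(\theta\ell)-\frac32\Big)+O(\ell\log\ell), \tag{8}
$$

and bounded shifts of the arguments affect only the error term. Suppose that $x_j=pj+r$, apart from boundedly many bounded entries. Since $\gcd(d,p)=1$, each $Y_c$ is then, with boundedly many exceptions, a progression of difference $p$ and length $\ell/d+O(1)$ starting at $O(1)$. Hence

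$$
\frac{(p-1)\ell^2}{2d}\log|t|+\log H(x)=-a_{d,t}(\ell)+O(\ell\log\ell). \tag{9}
$$

For $\gamma\notin\mathbb Z$ and integers $k$ of either sign, $\log|\Gamma(k+\gamma)|=k\log|k|-k+O(\log(2+|k|))$. So in case (F), for $x_j=pj+r$, formula (7) gives

$$
\log|M(x)|=-\kappa_p\ell^2+O(\ell\log\ell). \tag{10}
$$

Next we bound the effect of arbitrary displacements of the rows.

**Lemma 2.** *Let $\ell\ge2$, $L\ge1$ and $x_j=pj+m_j$ with $m\in\mathbb Z^\ell$. Then*

$$
|M(x)|\le\exp\Big(-a+\frac{C\ell^2}L+C\ell\log\ell\Big)\prod_j\rho^{-m_j}(CL^3)^{|m_j|}, \tag{11}
$$

*where $(a,\rho)=(a_{d,t}(\ell),\ell^{1/d})$ in case (E) and $(a,\rho)=(\kappa_p\ell^2,1)$ in case (F).*

*Proof.* Write $\|m\|=\sum|m_j|$ and $x^0=(pj)_{j<\ell}$. We use the inequality $\binom{b+k}{k}\le e^{b/L}(2L)^k$, which follows by expanding $(1+1/L)^{b+k}$. It gives

$$
\frac{|\Delta(x)|}{\Delta(x^0)}\le\prod_j\prod_{i\ne j}\Big(1+\frac{|m_j|}{|i-j|}\Big)\le\prod_j\binom{\ell+|m_j|}{|m_j|}^2\le e^{2\ell^2/L}(2L)^{2\|m\|}. \tag{12}
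$$

*Case (F).* Replacing $pj$ by $pj+m_j$ multiplies the $j$-th factor of (7) by a quotient of two products. Each product consists of the moduli of $|m_j|$ consecutive terms of a progression $\gamma_\pm+\mathbb Z$. The numerator is at most $\prod_{i=1}^{|m_j|}(C\ell+i)$ and the denominator is at least $c^{|m_j|}|m_j|!$. The quotient is therefore at most $e^{C\ell/L}(CL)^{|m_j|}$. Together with (10) and (12), this proves (11).

*Case (E).* We may assume $M(x)\ne0$. We claim that

$$
\prod_c|\Delta(X_c)|\le|\Delta(x)|^{1/d}\,e^{C\ell\log\ell+\|m\|}. \tag{13}
$$

This is a form of an inequality of Fomin and Lulov [FL]. Discard fewer than $d$ points so that all classes have the same size $\ell'$. The left side decreases by a factor at most $(p\ell+\|m\|)^\ell\le(p\ell)^\ell e^{\|m\|}$, and $|\Delta(x)|$ does not increase.

Let $\mu_c$ be the sum of the uniform probability measures on the circles of radius $1/2$ about the points of $X_c$. Then

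$$
\iint\log|z-z'|\,d\mu_c\,d\mu_c=2\log|\Delta(X_c)|-\ell'\log2,
$$

and a similar formula holds for $\sum_c\mu_c$. This double integral is a concave function on measures of fixed mass. Applying concavity to the average of the $\mu_c$ gives

$$
\sum_c\log|\Delta(X_c)|\le\frac1d\log|\Delta(x)|+\frac{d\ell'}2\log2
$$

for the reduced configuration. This proves (13).

For the factorials, put $y_j=\lfloor x_j/d\rfloor$, $y_j^0=\lfloor pj/d\rfloor$ and $k=y_j-y_j^0$. Then $|k|\le|m_j|$ and $|k-m_j/d|<1$. If $k\ge0$, then $y_j^0!/y_j!\le1/k!\le e^{\ell/L}(L/\ell)^k$. If $k<0$, then $y_j^0!/y_j!\le(p\ell)^{|k|}$. In both cases

$$
y_j^0!/y_j!\le\ell\,e^{\ell/L}\rho^{-m_j}(pL)^{|m_j|}. \tag{14}
$$

Finally, $\prod_c|\Delta(Y_c)|=d^{-\ell^2/2d+O(\ell)}\prod_c|\Delta(X_c)|$, and (8) gives

$$
|t|^{(p-1)\ell^2/2d}\,d^{-\ell^2/2d}\,\frac{\Delta(x^0)^{1/d}}{\prod_j y_j^0!}=\exp\big(-a_{d,t}(\ell)+O(\ell\log\ell)\big).
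$$

Inserting (12)–(14) into (6) proves (11). $\square$

### 2.2. The Bound

For a symmetric function $F$ of $\ell$ variables put

$$
\mathcal I_\ell[F]=\frac1{\ell!}\oint_{|z_i|=\rho}F(z)\,\Delta(z)\Delta(z^{-p})\prod_iw^0(z_i)\frac{dz_i}{2\pi iz_i}.
$$

Up to a negligible factor, this oscillatory integral obeys the same bound as an integral against a positive measure on an annulus.

**Proposition 1.** *Fix $0<\varepsilon<1/2$ and let $n$ be large. In case (E) let $0\le\ell\le n$, $\rho=\max(\ell,\sqrt n)^{1/d}$ and $a=a_{d,t}(\ell)$. In case (F) let $\ell=n$, $\rho=1$ and $a=\kappa_pn^2$. If $F$ is symmetric and holomorphic near the set $\{n^{-\varepsilon}\rho\le|z_i|\le n^\varepsilon\rho\}$, then*

$$
|\mathcal I_\ell[F]|\le\exp\big(-a+Cn^{2-\varepsilon/3}\big)\max|F|,
$$

*where the maximum is taken over that set.*

*Proof.* Suppose first that $\ell<\sqrt n$, which occurs only in case (E). On the contour, $|\Delta(z)\Delta(z^{-p})|\le2^{\ell^2}$ and $\prod|w^0(z_i)|\le e^{Cn}$. Since $a=O(n\log n)$, the claim follows.

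Otherwise expand $F=\sum_mF_m\prod_jz_j^{-m_j}$. By symmetry we may replace $\Delta(z^{-p})/\ell!$ with $\prod_{j=0}^{\ell-1}z_j^{-pj}$. Hence

$$
\mathcal I_\ell[F]=\sum_{m\in\mathbb Z^\ell}F_m\,M\big((pj+m_j)_j\big).
$$

Cauchy's estimate gives $|F_m|\le\max|F|\prod_j\rho^{m_j}n^{-\varepsilon|m_j|}$. Apply Lemma 2 with $2CL^3=n^\varepsilon$. The remaining sum is $\sum_m2^{-\|m\|}=3^\ell$. $\square$

## 3. Large-Size Asymptotics of the Determinants

Lower bounds will come from a standard minimum modulus argument.

**Lemma 3.** *Let $f_n$ be entire functions on $\mathbb C^k$ such that $\log|f_n|\le C_Bn^{2-\eta}$ on each ball $|z|\le B$. Suppose that $\log|f_n(z_n)|\ge-Cn^{2-\eta}$ for a bounded sequence $z_n$. Then*

$$
\log|f_n(z)|=O(n^{2-\eta}\log^2n)
$$

*for almost every $z$. If $k=1$, this holds for nearly every $z$.*

*Proof.* Let $k=1$ and fix $B$. By Jensen's formula, $f_n$ has $O(n^{2-\eta})$ zeros in $|z-z_n|<2B$. Divide $f_n$ by the Blaschke product of these zeros. By Harnack's inequality, the logarithm of the modulus of the quotient is $O(n^{2-\eta})$ on $|z-z_n|\le B$.

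Outside the discs of radius $\delta_n=e^{-\log^2n}$ about the zeros, each Blaschke factor has modulus at least $c\delta_n$. So the estimate holds outside $O(n^2)$ discs of radius $\delta_n$. Since $\sum n^2\delta_n^s<\infty$ for every $s>0$, the points lying in infinitely many of these discs form a set of dimension zero.

For $k>1$, apply this argument on each complex line through $z_n$. In polar coordinates, the exceptional set has volume $O(n^2\delta_n^2)$, and the Borel–Cantelli lemma applies. $\square$

### 3.1. Exponential Weights: Proof of Theorem 1

We have $D_n^{(r)}[e^V]=\mathcal I_n[F]$ in case (E), with

$$
F=\prod_iz_i^{-r}e^{V(z_i)-tz_i^d}.
$$

Take $\varepsilon=1/(4d^2)$. On the annulus of Proposition 1, $\log|F|\le Cn^{2-1/(2d)}$. This proves part 1, locally uniformly in the coefficients of $V$.

*Part 3.* If $\beta^b$ occurs in the Taylor expansion of $(e^{\beta V})_m$, then $m\le db$. When $m=db$, only the top term of $V$ contributes. In every term of the determinant the indices sum to $\Sigma=(p-1)\binom n2+rn$. If $d\mid n$ and $r\ge0$, then $D_n^{(r)}[e^{tz^d}]\neq0$ by Lemma 1, and so

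$$
D_n^{(r)}[e^{\beta V}]=\beta^{\Sigma/d}D_n^{(r)}[e^{tz^d}]\,f_n(\beta),
$$

where $f_n$ is entire and $f_n(0)=1$. By (6) and (9), the prefactor has modulus $\exp(-a_{d,\beta t}(n)+O(n\log n))$. Part 1 gives $\log|f_n|\le C_Bn^{2-\eta}$ on $|\beta|=B$, and hence on the disc. Lemma 3 now proves part 3.

*Part 2.* Fix $t$ and regard $e^{a_{d,t}(n)}D_n^{(r)}[e^V]$ as an entire function of the $t_k$. By Cauchy's estimate and Lemma 3, it suffices to find one Taylor coefficient of modulus at least $e^{-Cn\log n}$. Set the lower coefficients other than $t_{\pm1}$ equal to zero. Put

$$
x_j=\max(pj+r,\,j),\qquad b=\sum_j(x_j-pj-r)=O(1).
$$

Since $\partial w_m/\partial t_{-1}=w_{m+1}$, each differentiation in $t_{-1}$ raises one row index by one. A minor with two equal row indices vanishes, so the order of the rows is preserved. At $t_{-1}=0$ a row with negative index vanishes. Every increasing sequence of non-negative integers that dominates $(pj+r)_j$ also dominates $x$. Therefore the $b$-th derivative at $t_{-1}=0$ is a positive integer multiple of $\det(w_{x_j-k})$.

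If $d=1$, formulas (6) and (9) finish the proof. If $d>1$, this last determinant is the Schur function of the partition $\mu$ with parts $x_j-j$. It is evaluated where the first power sum is $t_1$, the $d$-th is $dt$, and the others vanish.

Let $\mu^0$ be the $d$-core of $\mu$. Its size is bounded because $|X_c|=n/d+O(1)$. In the Murnaghan–Nakayama rule, remove the rim hooks of length $d$ first. All ways of reaching the core carry the same sign, and they are counted by standard tableaux of the $d$-quotient [JK, §2.7]. Thus the coefficient of $t_1^{|\mu^0|}$ is

$$
\pm\frac{f^{\mu^0}}{|\mu^0|!}\,t^{(|\mu|-|\mu^0|)/d}\,H(x),
$$

where $f^{\mu^0}\ge1$ is the number of standard tableaux of the core. By (9), this has the required size. $\square$

### 3.2. Fisher–Hartwig Weights: Proof of Theorem 2

Apply Proposition 1 in case (F) with $F=\prod_iz_i^{-r}e^{\beta V(z_i)}$. For small $\varepsilon$ we have $\log|F|\le Cn^{3/2}$ on the annulus, locally uniformly in $\beta$. So $e^{\kappa_pn^2}D_n^{(r)}[w^0e^{\beta V}]$ satisfies the upper bound in Lemma 3. By (10), it satisfies the lower bound at $\beta=0$. $\square$

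## 4. The Weyl Law for Exponential Weights

### 4.1. From Fredholm Coefficients to Eigenvalues

Put

$$
\mathcal M(R)=\max_{n\ge0}\big(nR+\log|c_n|\big),\qquad \mathcal J(R)=\int_{-\infty}^RN(s)\,ds=\sum_i\log^+\big(|\lambda_i|e^R\big).
$$

**Lemma 4.** *If $|c_n|\le C\exp(-cn^{1+1/g})$, then $N(R)=O(R^g)$ and $\mathcal J(R)=\mathcal M(R)+O(R^g)$.*

*Proof.* In $\sum|c_n|e^{nR}$ the terms with $n>C'R^g$ contribute $O(1)$, and $c_0=1$. Jensen's formula therefore gives $\mathcal J(R)\le\mathcal M(R)+O(\log R)=O(R^{g+1})$. Hence $N(R)\le\mathcal J(2R)/R=O(R^g)$. Conversely, Cauchy's estimate gives

$$
\mathcal M(R)\le\sum_i\log\big(1+|\lambda_i|e^R\big)\le\mathcal J(R)+\sum_{k\ge0}e^{-k}N(R+k+1)=\mathcal J(R)+O(R^g).\qquad\square
$$

Since $N$ is monotone, asymptotics of $\mathcal J$ can be differentiated. Suppose that on $[R/2,2R]$ we have $\mathcal J=\Phi+O(E)$ and $\Phi''=O(B)$, with $\sqrt{E/B}\le R/2$. Difference quotients with step $\sqrt{E/B}$ then give

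$$
N(R)=\Phi'(R)+O(\sqrt{EB}). \tag{15}
$$

### 4.2. The Fredholm Coefficients

Let $V$ be as in Theorem 4. Its constant term only rescales $\mathcal L_{e^V}$, which changes (4) by $O(1)$. We may therefore write $V=V_++V_-$, where $V_+$ and $V_-$ contain the positive and negative powers of $z$. Abbreviate $a_\pm=a_{d_\pm,\tau_\pm}$ and $\nu_\pm=\nu_{d_\pm,\tau_\pm}$.

**Lemma 5.** *For $w=e^V$ and large $n$, locally uniformly in the coefficients with $\tau_\pm\ne0$,*

$$
|c_n|\le\sum_{n_++n_-=n}\exp\big(-a_+(n_+)-a_-(n_-)+Cn^{2-\eta}\big).
$$

*Proof.* Start from $c_n=\frac1{n!}\sum_{j\in\mathbb Z^n}\det(w_{pj_a-j_b})_{a,b}$. Write the entries of row $a$ as Cauchy integrals in $z_a$. Use a circle of radius $\rho_+>1$ if $j_a\ge0$, and one of radius $1/\rho_-<1$ if $j_a<0$. The sums over $j_a$ are then convergent geometric series. Cauchy's determinant formula yields

$$
c_n=\sum_{n_++n_-=n}\frac{(-1)^{n_-}}{n_+!\,n_-!}\oint\frac{\Delta(z)\Delta(z^{-p})}{\prod_{a,b}(1-z_bz_a^{-p})}\prod_aw(z_a)\frac{dz_a}{2\pi iz_a},
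$$

with $n_+$ variables on the outer circle and $n_-$ on the inner one. The radii may be chosen separately in each summand.

Keep the name $z_a$ for the outer variables, and write the inner ones as $1/\zeta_b$. Up to sign, a summand is $\mathcal I_{n_+}\mathcal I_{n_-}[F]$, with model weights $e^{\tau_+z^{d_+}}$ and $e^{\tau_-\zeta^{d_-}}$, where

$$
F=\frac{\prod_ae^{V(z_a)-\tau_+z_a^{d_+}}}{\prod_{a,a'}(1-z_{a'}z_a^{-p})}\cdot\frac{\prod_b\zeta_b^{1-p}e^{V(1/\zeta_b)-\tau_-\zeta_b^{d_-}}}{\prod_{b,b'}(1-\zeta_{b'}\zeta_b^{-p})}\cdot\prod_{a,b}\frac{(1-z_a^{-1}\zeta_b^{-1})(1-z_a^{-p}\zeta_b^{-p})}{(1-z_a^{-p}\zeta_b^{-1})(1-z_a^{-1}\zeta_b^{-p})}.
$$

Let $d=\max d_\pm$ and $\varepsilon=1/(4(p+1)d^2)$, and take $\rho_\pm$ as in Proposition 1. Then $\rho_\pm\ge n^{1/(2d)}$. On the corresponding annuli, each factor of the form $1-(\text{monomial})$ equals $1+O(n^{-1/(4d)})$. The argument of each exponential is $O(n^{1-1/(2d)})$. So $F$ is holomorphic there, and $\log|F|\le Cn^{2-1/(4d)}$. Now apply Proposition 1 in each group of variables. $\square$

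The next lemma shows that this bound is attained by one Taylor coefficient, which is a product of two slanted determinants.

**Lemma 6.** *Let $w=\exp(\beta_+V_++\beta_-V_-)$. For $k_\pm\ge1$ put*

$$
n=d_+k_++d_-k_-+1,\qquad B_\pm=\frac{p-1}{d_\pm}\binom{d_\pm k_\pm+1}2 .
$$

*The coefficient of $\beta_+^{B_+}\beta_-^{B_-}$ in $c_n$ is*

$$
D^{(p-1)}_{d_+k_+}\big[e^{\tau_+z^{d_+}}\big]\cdot D^{(p-1)}_{d_-k_-}\big[e^{\tau_-z^{d_-}}\big],
$$

*and its modulus is $\exp(-a_+(d_+k_+)-a_-(d_-k_-)+O(n\log n))$. If $k_+=k_-$, every other monomial of $c_n$ has larger total degree.*

*Proof.* A monomial $\beta_+^{b_+}\beta_-^{b_-}$ occurs in $w_m$ only if $-d_-b_-\le m\le d_+b_+$. In the two extreme cases, only the corresponding extreme term of $V$ contributes.

Consider a term $\prod_{j\in S}w_{pj-\sigma j}$ of (2), where $\sigma$ is a permutation of $S$. Let $S$ have $n_++1$ non-negative and $n_-$ negative elements, so that $n_++n_-=n-1$. Then

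$$
\sum_{j\in S,\,j\ge0}(pj-\sigma j)\ge(p-1)\binom{n_++1}2,\qquad\sum_{j\in S,\,j<0}(\sigma j-pj)\ge(p-1)\binom{n_-+1}2 .
$$

Both are equalities exactly when $S=[-n_-,n_+]$ and $\sigma$ preserves the non-negative part of $S$. So the exponent of $\beta_\pm$ in this term is at least $\frac{p-1}{d_\pm}\binom{n_\pm+1}2$.

Unless $n_\pm=d_\pm k_\pm$, one of these two bounds exceeds $B_\pm$. If $n_\pm=d_\pm k_\pm$, only the equality cases contribute to the stated monomial, and they sum to a block diagonal determinant. The negative block gives the second factor after the substitution $j\mapsto-1-j$. The non-negative block gives the first factor after expansion along the row $j=0$. The modulus follows from (6) and (9).

Finally, let $k_+=k_-=k$. The sum of the two lower bounds is a convex function of $n_+$. It increases by $(p-1)/d_\pm$ when $n_+$ moves from $d_+k$ to $d_+k\pm1$. So it has a strict minimum at $d_+k$. $\square$

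### 4.3. Proof of Theorem 4

Put

$$
\Phi(R)=\sum_\pm\max_{x\ge0}\big(xR-a_\pm(x)\big).
$$

The maxima are attained at $x=\nu_\pm(R)$. Hence $\Phi'=\nu_++\nu_-$ and $\Phi''=O(1)$. By Lemma 5, only indices $n=O(R)$ matter in $\mathcal M(R)$, and $\mathcal M(R)\le\Phi(R)+O(R^{2-\eta})$. By Lemma 4 with $g=1$ and by (15), it remains to prove

$$
\mathcal M(R)\ge\Phi(R)-O(R^{2-\eta}). \tag{16}
$$

*Part 1.* Here $a_\pm$, $\nu_\pm$ and $\Phi$ refer to the potential $\beta V$. Since $|\tau_+|=|\tau_-|$, we have $\nu_+/d_+=\nu_-/d_-$. Let $n=(d_++d_-)k+1$ with $k$ large, and choose $R_k$ so that $\nu_\pm(R_k)=d_\pm k$. Whenever $n_++n_-=n$,

$$
a_+(n_+)+a_-(n_-)\ge nR_k-\Phi(R_k)\ge a_+(d_+k)+a_-(d_-k).
$$

Let $f_n(\beta)$ be $c_n$ divided by its lowest-order term in $\beta$. This function is entire and $f_n(0)=1$. Lemmas 5 and 6 and the last inequality show that $\log|f_n|\le C_Bn^{2-\eta}$ on $|\beta|=B$, and hence on the disc. By Lemma 3, for nearly every $\beta$,

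$$
\log|c_n|=-a_+(d_+k)-a_-(d_-k)+O(n^{2-\eta}).
$$

Taking $k$ nearest to $\nu_\pm(R)/d_\pm$ gives (16). Formula (5) follows by inverting (4).

*Part 2.* The Toeplitz matrix of $e^{\tau_+z+\tau_-/z}$ is a limit of products of bidiagonal matrices with symbols $1+\tau_\pm z^{\pm1}/l$. By the Cauchy–Binet formula, its minors are power series in $\tau_\pm$ with non-negative coefficients. The same is therefore true of $c_n$. For $\tau_\pm>0$, it follows that $c_n$ is at least as large as each monomial found in Lemma 6. Taking $k_\pm$ nearest to $\nu_\pm(R)$ gives (16). $\square$

## 5. Random Symbols

We use the Carbery–Wright inequality [CW, Theorem 8]. If $f$ is a non-zero complex polynomial of degree at most $n$ in finitely many real Gaussian variables, then

$$
\mathbb P\big(|f|\le\delta^n\|f\|_{L^2}\big)\le Cn\delta,
$$

with an absolute constant $C$.

**Lemma 7.** *Let $w$ be a random symbol of type $\phi$. For each $n$ let $f_n$ be a sum of terms $\pm w_{m_1}\cdots w_{m_n}$, and call $\sum_i\phi(m_i)$ the cost of a term. Suppose that $Z_n=\sum_{\rm terms}e^{-\mathrm{cost}}$ is finite. Suppose also that some monomial, of cost $K_n$, occurs in exactly one term. Then almost surely, for large $n$,*

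$$
-K_n-Cn\log n\le\log|f_n|\le\log Z_n+Cn\log n .
$$

*Proof.* Hölder's inequality gives $\mathbb E|f_n|\le(Cn)^{n/2}Z_n$. The upper bound follows from Markov's inequality and the Borel–Cantelli lemma.

For the lower bound, condition on all Gaussian variables except the $\xi_{\pm m_i}$ of the distinguished monomial. Then $f_n$ is a polynomial of degree $n$ in which $\prod\xi_{m_i}$ has coefficient $\pm e^{-K_n}$. The Wick monomials of degree $n$ in the $\xi_m$ are orthogonal to each other and to all polynomials of lower degree, and they have norm at least $1$. So the conditional $L^2$ norm of $f_n$ is at least $e^{-K_n}$. Apply the Carbery–Wright inequality with $\delta=n^{-3}$, and then Borel–Cantelli. $\square$

### 5.1. The Determinants: Proof of Theorem 3

Terms of the determinant correspond to matchings between the points $pj+r$ and the points $qk$. The monomial records the multiset of differences. By Lemma 7, it suffices to find an asymptotically cheapest matching that is determined by its differences.

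Let $\alpha\ge1$. By convexity the increasing matching is cheapest. It is the unique minimizer of the sum of squared differences, so it is determined by its differences. Its cost is asymptotic to $\kappa(p-q)^\alpha n^{1+\alpha}/(1+\alpha)$.

Let $\alpha<1$. The minimal cost, divided by $\kappa n^{1+\alpha}$, converges to the optimal cost of transporting the uniform law on $[0,p]$ to the uniform law on $[0,q]$ for the cost $|x-y|^\alpha$. This cost is a metric, so the common mass may be left in place; compare [M].

The remaining mass is $1-q/p$. It has density $1/p$ on $[q,p]$ and must be moved to density $1/q-1/p$ on $[0,q]$. Since $\partial_x\partial_y(x-y)^\alpha>0$ for $x>y$, the decreasing coupling is optimal. Its cost is

$$
\int_0^{1-q/p}\Big(\frac{p^2s}{p-q}\Big)^\alpha ds=\frac{(p-q)p^{\alpha-1}}{1+\alpha}.
$$

To realize this cost, first match all pairs whose difference lies in $[0,q)$. These pairs are disjoint because $p>q$. Then match the remaining points in decreasing order. The cost of this matching is asymptotically optimal.

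Any matching with the same differences must contain all the pairs of the first kind. On the remaining points, the decreasing matching is the unique maximizer of the sum of squared differences. So our matching is determined by its differences. $\square$

### 5.2. The Eigenvalues: Proof of Theorem 5

Put

$$
\psi(j)=\phi\big((A-I)j\big),\qquad G(j)=\sum_i\operatorname{sgn}(\Lambda_i-1)\,|j^{(i)}| .
$$

The triangle inequality in each coordinate gives

$$
\phi(Aj-k)\ge\psi(j)+G(j)-G(k). \tag{17}
$$

Fix $0<\theta<1$ and use the Hilbert space with squared norm $\sum|f_k|^2e^{2\theta G(k)}$. Almost surely $\sum|w_m|e^{\theta\phi(m)}<\infty$. By (17), row $j$ of $\mathcal L_w$ in the normalized basis then has norm $O(e^{-\theta\psi(j)})$. So $\mathcal L_w$ is of trace class, and (2) shows that its eigenvalues do not depend on $\theta$.

Let $\Psi_n$ be the sum of the $n$ smallest values of $\psi$ on $\mathbb Z^g$, counted with multiplicity. Then $\Psi_n\asymp n^{1+1/g}$. By (17), the term of $c_n$ indexed by $(S,\sigma)$ has cost at least $\sum_{j\in S}\psi(j)\ge\Psi_n$. Therefore

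$$
Z_n\le e^{-(1-2/n)\Psi_n}\Big(\sum_je^{-\psi(j)/n}\Big)^n\Big(\sum_me^{-\phi(m)/n}\Big)^n\le e^{-\Psi_n+Cn\log n}.
$$

Next let $Q(m)=\sum_i(m^{(i)})^2$. Order $\mathbb Z^g$ by $\psi(j)$, breaking ties by $Q((A-I)j)$ and then arbitrarily. Let $S_n$ consist of the first $n$ points. The monomial $\prod_{j\in S_n}w_{(A-I)j}$ has cost $\Psi_n$. We claim that it occurs only once.

Suppose that $(S,\sigma)$ produces it. Then $S$ also minimizes the sum of $\psi$. By the choice of ordering,

$$
\sum_{j\in S}Q((A-I)j)\ge\sum_{j\in S_n}Q((A-I)j).
$$

On the other hand, equality of the monomials gives

$$
\sum_{j\in S_n}Q((A-I)j)=\sum_{j\in S}Q(Aj-\sigma j)=\sum_{j\in S}Q((A-I)j)+\sum_{j\in S}\sum_i\Lambda_i\big((j-\sigma j)^{(i)}\big)^2 .
$$

As all $\Lambda_i$ are positive, $\sigma$ is the identity. Since $A-I$ is injective, $S=S_n$. This proves the claim.

Lemma 7 now gives $\log|c_n|=-\Psi_n+O(n\log n)$ almost surely. Let $C_A$ be the coefficient of $R^g$ in Theorem 5. Counting lattice points gives $\#\{j:\psi(j)\le R\}=C_AR^g+O(R^{g-1})$. Consequently

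$$
\mathcal M(R)=\sum_j\big(R-\psi(j)\big)^++O(R^g\log R)=\frac{C_A}{g+1}R^{g+1}+O(R^g\log R).
$$

Lemma 4 and (15), with $E=R^g\log R$ and $B=R^{g-1}$, complete the proof. $\square$

## 6. Nonlinear Expanding Maps: Proof of Theorem 6

The resonances of $T_\beta$ are the non-zero eigenvalues of its Perron–Frobenius operator on analytic functions. Its matrix is slanted, with a symbol that depends on the row:

$$
\mathcal L_{jk}=\frac1{2\pi}\int_0^{2\pi}e^{ikx-ijT_\beta(x)}dx=\big(e^{-ij\beta v}\big)_{pj-k}.
$$

### 6.1. The Upper Bound

Let $\beta$ range over a small complex disc centered at a point of $I$. There are $\delta>0$ and $\Lambda>1$ such that $\pm\operatorname{Im}T_\beta(x\pm i\delta)\ge\Lambda\delta$ for real $x$. Shifting the contour gives

$$
|\mathcal L_{jk}|\le e^{\delta|k|-\Lambda\delta|j|}.
$$

So $\mathcal L$ is of trace class on the space with weights $e^{\delta'|k|}$, where $\delta<\delta'<\Lambda\delta$. Each term of its principal minor on $S$ is at most $\exp(-(\Lambda-1)\delta\sum_{j\in S}|j|)$ in modulus.

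It follows that the $c_n(\beta)$ are holomorphic on a connected open set $U\supset I$, and that $|c_n|\le Ce^{-cn^2}$ locally uniformly. Lemma 4 gives $N(R)=O(R)$.

### 6.2. The Lower Bound

Let $n=2dk+1$, and let $\tau>0$ be the modulus of the top Fourier coefficient of $v$. The term $(S,\sigma)$ of $c_n$ vanishes at $\beta=0$ to order at least

$$
\frac1d\sum_{j\in S}|pj-\sigma j|\ge\frac{p-1}d\sum_{j\in S}|j|\ge(p-1)k(dk+1).
$$

Equality forces $S=[-dk,dk]$, and it forces $\sigma$ to fix $0$ and preserve signs. As in Lemma 6, the coefficient of $\beta^{(p-1)k(dk+1)}$ in $c_n$ therefore has modulus $|W|^2$, where

$$
W=\det_{1\le j,l\le dk}\big((e^{j\tau z^d})_{pj-l}\big).
$$

This determinant splits into $d$ blocks of size $k$. For $1\le c\le d$, take the columns $l=c+dh$ with $0\le h<k$, and the rows with $pj\equiv c\pmod d$. Put $y_j=(pj-c)/d\ge0$. The entries of the block are

$$
\frac{(j\tau)^{y_j-h}}{(y_j-h)!}=\frac{(j\tau)^{y_j}}{y_j!}\,\tau^{-h}\prod_{i=0}^{h-1}\Big(\frac pd-\frac{c/d+i}{j}\Big).
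$$

The last product is a polynomial of degree $h$ in $1/j$. Its leading coefficient is, up to sign, the rising factorial $(c/d)_h$. So the determinant of the block has modulus

$$
\tau^{\sum y_j-\binom k2}\prod_j\frac{j^{y_j}}{y_j!}\ \prod_{h<k}(c/d)_h\ \prod_{j<j'}\frac{j'-j}{jj'} .
$$

Here $j^{y_j}/y_j!\ge p^{-y_j}$. Both $\prod_h(c/d)_h$ and $\prod(j'-j)$ are at least $k^{k^2/2}e^{-Ck^2}$, while $\prod jj'\le(dk)^{k^2}$. Hence $|W|\ge e^{-Cn^2}$.

The functions $n^{-2}\log|c_n(\beta)|$, for $n=2dk+1$, are subharmonic and locally uniformly bounded above on $U$. By Jensen's formula and the bound on $W$, their means over a fixed small circle about $0$ are bounded below. By Fatou's lemma, their upper limit is not identically $-\infty$.

The Brelot–Cartan theorem [Ra, Theorem 3.4.3] states that such an upper limit agrees with a subharmonic function outside a set of capacity zero. That function is not identically $-\infty$, because the upper limit is finite almost everywhere on the circle. So for all $\beta\in U$ outside a set of capacity zero, there is $C>0$ such that $|c_n|\ge e^{-Cn^2}$ for infinitely many $n$.

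For these $n$ and $R=2Cn$ we have $\mathcal M(R)\ge R^2/(4C)$. Lemma 4 then gives $\limsup N(R)/R>0$, which is the required lower bound. $\square$

## List of Symbols

| Symbol | Description | Definition |
|---|---|---|
| $D_n^{(r)}[w]$ | The $pj-k$ determinant with offset $r$ | (1) |
| $\mathcal L_w$, $\lambda_i$, $N(R)$ | The slant Toeplitz operator, its eigenvalues and their counting function | §1 |
| $c_n$ | The Fredholm coefficients | (2) |
| $a_{d,t}$, $\nu_{d,t}$ | The determinant rate and the inverse of its derivative | §1.1 |
| $M(x)$, $H(x)$ | A minor of a model weight and its product factor | §2 |
| $\mathcal I_\ell[F]$ | The slanted multiple integral | §2.2 |
| $\mathcal M(R)$, $\mathcal J(R)$ | The logarithm of the maximal term and the integrated counting function | §4.1 |
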